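# The finiteness length of lattices in thick buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gandini proved that a non-uniform lattice on an $n$-dimensional CAT(0) polyhedral complex is not of type $FP_n$, and raised the problem of computing its finiteness length. We solve this problem for all lattices on all sufficiently thick 2-spherical buildings. The answer is read off from full subcomplexes of the nerve of the Weyl group. In particular, a Kac–Moody group over a large finite field whose Weyl group is $n$-spherical but not $(n+1)$-spherical is of type $F_{2n-1}$ and not of type $FP_{2n}$. We also prove the conjecture that a Kac–Moody group that is not 2-spherical is not finitely presented over any finite field. A main ingredient is a proof, for finite buildings of every type, of Abramenko's conjecture on the sphericity of opposition complexes.

## 1. Introduction

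The *finiteness length* of a group is $\phi(\Gamma)=\sup\{k:\Gamma\text{ is of type }FP_k\}$. Throughout, $\Lambda$ is a non-zero commutative ring.

Let $(W,S)$ be a Coxeter system with $S$ finite. A subset $J\subseteq S$ is *spherical* if $W_J=\langle J\rangle$ is finite. The system is *$n$-spherical* if all subsets of size at most $n$ are spherical. The *nerve* $L$ is the simplicial complex of non-empty spherical subsets. For $E\subseteq S$, let $L_E$ be the full subcomplex on $E$.

We regard a building $\mathcal C$ of type $(W,S)$ as a set of chambers with a Weyl distance $\delta$, as in [AB]. A residue of type $J$ has *rank* $|J|$ and *cotype* $S\setminus J$. For $q\ge2$, call $\mathcal C$ *$q$-thick* if every panel is finite and has at least $q+1$ chambers.

A *lattice on $\mathcal C$* is a group $\Gamma$ acting by type-preserving automorphisms, with finite chamber stabilisers, such that
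$$\sum_{c\in\Gamma\backslash\mathcal C}|\Gamma_c|^{-1}<\infty .$$
It is *uniform* if $\Gamma\backslash\mathcal C$ is finite. Up to finite index, this definition covers every lattice in a closed cocompact group of automorphisms of $\mathcal C$.

A *twin building group* is a group $G$ acting strongly transitively on a 2-thick twin building $(\mathcal C_+,\mathcal C_-,\delta^*)$, such that pairs of opposite chambers have finite stabilisers. We write $B$ for the stabiliser of a chamber of $\mathcal C_-$. The main examples are the minimal Kac–Moody groups $\mathcal G(\mathbb F_q)$. They are finitely generated and their buildings are $q$-thick.

### Previous results

* Gandini [Ga] proved that a non-uniform lattice on a locally finite $n$-dimensional CAT(0) polyhedral complex has $\phi<n$.
* For $S$-arithmetic groups over function fields, $\phi$ is given by the Rank Theorem of Bux–Köhl–Witzel [BKW], whose upper bound is due to Bux–Wortman [BW]. The proof uses reduction theory.
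* For general lattices on very thick 2-spherical buildings, property (T) gives finite generation; see Dymara–Januszkiewicz [DJ]. I know of no general positive result in higher degrees.
* Abramenko–Mühlherr [AM] proved that 2-spherical groups $\mathcal G(\mathbb F_q)$ are finitely presented for $q\ge4$. Outside the affine case, the best higher results are those of Marchionna [Ma], which extend work of Abramenko [Ab96, Ab04]. If $W$ is $n$-spherical and $q$ is large, then $\mathcal G(\mathbb F_q)$ and $B$ are of type $FP_{n-1}(\mathbb Q)$. They are of type $F_{n-1}$ if all spherical subdiagrams are classical.
* It has been conjectured that $\mathcal G(\mathbb F_q)$ is never finitely presented if $W$ is not 2-spherical. Abramenko–Gates [AG] proved this for certain families of diagrams, including those of rank 3.
* Abramenko [Ab96, Conjecture 1] conjectured that opposition complexes in sufficiently thick spherical Moufang buildings are spherical, and proved it in the classical types. For finite thickness, Marchionna [Ma] proved the analogue for rational homology in all types.

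### New results

For a lattice $\Gamma$ put
$$\mathcal E(\Gamma)=\{E\subseteq S:\ \Gamma\text{ has infinitely many orbits on residues of cotype }E\}.$$
Residues of cotype $E$ correspond to simplices with vertex types $E$ in the simplicial building. The family $\mathcal E(\Gamma)$ is closed under supersets and does not contain $\emptyset$. It is empty exactly when $\Gamma$ is uniform.

**Theorem A.** *For every $r$ there is a number $q(r)$ with the following property. Let $\Gamma$ be a lattice on a $q(r)$-thick 2-spherical building of rank at most $r$, and let $k\ge1$. Then:*

1. *$\Gamma$ is of type $FP_k(\Lambda)$ if and only if $L_E$ is $(k-1)$-acyclic over $\Lambda$ for all $E\in\mathcal E(\Gamma)$.*
2. *$\Gamma$ is of type $F_k$ if and only if $L_E$ is $(k-1)$-connected for all $E\in\mathcal E(\Gamma)$.*

*In particular,*
$$\phi(\Gamma)=\inf\{j:\ \widetilde H_j(L_E;\mathbb Z)\ne0\text{ for some }E\in\mathcal E(\Gamma)\}.$$

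No arithmeticity, Moufang property or transitivity is assumed.

**Corollary B.** *Let $\Gamma$ and its building $\mathcal C$ be as in Theorem A.*

1. *If $W$ is $n$-spherical, then $\Gamma$ is of type $F_{n-1}$.*
2. *Suppose $\mathcal C=\mathcal C_1\times\dots\times\mathcal C_m$, where $\mathcal C_i$ has irreducible affine or compact hyperbolic type and rank $d_i+1\ge3$. Suppose $\Gamma$ is non-uniform. Let $d$ be the minimum of $\sum_{i\in I}d_i$ over all $I$ such that $\Gamma$ has infinitely many orbits on $\prod_{i\in I}\mathcal C_i$. Then $\Gamma$ is of type $F_{d-1}$ and not of type $FP_d(\Lambda)$.*

For $m=1$, every non-uniform lattice therefore attains Gandini's bound.

**Theorem C.** *Let $G$ be a twin building group whose Weyl group is $n$-spherical but not $(n+1)$-spherical, with $n\ge2$. Suppose its buildings are $q$-thick, with $q\ge q(2|S|)$ and $q>|S|$. Then $G$ is of type $F_{2n-1}$ and not of type $FP_{2n}(\Lambda)$. The subgroup $B$ is of type $F_{n-1}$ and not of type $FP_n(\Lambda)$.*

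**Theorem D.** *A twin building group whose Weyl group is not 2-spherical is not of type $FP_2(\Lambda)$. In particular, it is not finitely presented.*

Theorem D holds for Kac–Moody groups over every finite field. Together, Theorems C and D give
$$\phi(\mathcal G(\mathbb F_q))=2n-1$$
for every non-spherical diagram and all large $q$, where $n+1$ is the least size of a non-spherical subdiagram. For example, $E_{10}(\mathbb F_q)$ is of type $F_{15}$ and not of type $FP_{16}$ for large $q$. The result of [Ma] gives $FP_7(\mathbb Q)$ for this group.

Call a set $A$ of chambers *$\varepsilon$-full* if $|A\cap p|\ge(1-\varepsilon)|p|$ for every panel $p$ that meets $A$. If $A$ lies in a finite building $\Delta$, let $\Delta(A)$ be the order complex of the poset of proper residues that meet $A$. This is the barycentric subdivision of the subcomplex generated by $A$ in the simplicial building.

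**Theorem E.** *For every $d$ there are $\varepsilon_d\in(0,1)$ and $q_d$ with the following property. If $\Delta$ is a finite $q_d$-thick building of rank $e\le d$, and $A\subseteq\Delta$ is non-empty and $\varepsilon_d$-full, then $\Delta(A)$ is $(e-2)$-connected.*

In a finite $q$-thick building, the chambers opposite a given chamber form a $\frac1{q+1}$-full set, and so does any union of such sets. Theorem E therefore proves Abramenko's conjecture for finite buildings, including those of types $F_4,E_6,E_7,E_8$.

The constants are effective, but much larger than those in [Ab96, Ma]. Some thickness assumption is needed in Theorem C, since there are 2-spherical examples over $\mathbb F_2$ that are not finitely presented [Bi].

### Method

We construct a Morse function on the building by solving a fixed point equation in $L^2(\Gamma\backslash\mathcal C)$. It has the essential local features of the codistance filtrations of Abels and Abramenko [Ab96], but it exists for every lattice. Its descending links are controlled by Theorem E, which gives the positive results. For the negative results we modify the function so that one distant residue is added last.

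The spectral input is of the kind used in [DJ]. The fixed point equation was suggested by Margulis functions in homogeneous dynamics and by the "fat faces" of Evra–Kaufman [EK]. The averaging over apartments in §5 follows an idea of Gromov; see [LMM].

## 2. Standard tools

We use the basic theory of buildings and twin buildings from [AB]. The *Davis complex* of a building is the order complex of its poset of spherical residues. It is contractible [Da], and it is locally finite if panels are finite.

A space is $k$-acyclic if $\widetilde H_j=0$ for all $j\le k$, where $\widetilde H_{-1}(\emptyset;\Lambda)=\Lambda$. Thus "$(-1)$-acyclic" and "$(-1)$-connected" mean non-empty, and lower conditions are vacuous. The join of an $a$-connected and a $b$-connected complex is $(a+b+2)$-connected.

**Morse lemma** (cf. [BB]). Let $f$ map the vertices of a simplicial complex $X$ to a well-ordered set, with adjacent vertices having different values. The *descending link* of a vertex is the full subcomplex of its link on the vertices of smaller value. Let $X'$ be the full subcomplex on a sublevel set of $f$.

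* If all vertices outside $X'$ have $(k-1)$-connected descending links, then $(X,X')$ is $k$-connected.
* If these links are $(k-1)$-acyclic over $\Lambda$, then $H_j(X,X';\Lambda)=0$ for $j\le k$.

Indeed, $X$ is obtained from $X'$ by successively coning off these links.

**Brown's criterion** ([Br, §§2–3]; the proof over $\Lambda$ is the same as over $\mathbb Z$). Let $\Gamma$ act with finite stabilisers on a contractible simplicial complex. Let $(X_t)$ be an increasing exhaustion by invariant cocompact subcomplexes.

* $\Gamma$ is of type $FP_k(\Lambda)$ if and only if, for all $j<k$ and all $t$, the map $\widetilde H_j(X_t;\Lambda)\to\widetilde H_j(X_{t'};\Lambda)$ is zero for some $t'\ge t$.
* If $\Gamma$ is finitely presented, then for all $t$ the map $\pi_1(X_t)\to\pi_1(X_{t'})$ is trivial for some $t'\ge t$.
* If some $X_t$ is $(k-1)$-connected, then $\Gamma$ is of type $F_k$.

**The Feit–Higman theorem** [FH]. A finite thick generalised $m$-gon has $m\in\{2,3,4,6,8\}$. Its panels of the two types have constant sizes $a+1$ and $b+1$. The square of the second singular value of its incidence matrix is, respectively,
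$$0,\quad a,\quad a+b,\quad a+b+\sqrt{ab},\quad a+b+\sqrt{2ab}.$$
In every case this singular value is at most $\sqrt a+\sqrt b$.

## 3. Spectral estimates

Let $\Gamma$ be a lattice on a $q$-thick 2-spherical building $\mathcal C$ of rank at most $r$, where $r\geq 1$. The case where $\mathcal C$ is finite and $\Gamma=1$ is allowed.

Give $\Omega=\Gamma\backslash\mathcal C$ the probability measure $\mu$ proportional to $|\Gamma_c|^{-1}$. View $\mathcal H=L^2(\Omega,\mu)$ as a space of real $\Gamma$-invariant functions on $\mathcal C$. For any $J\subseteq S$, let $\mathcal H_J$ be the subspace of functions that are constant on $J$-residues, and let $P_J$ be the orthogonal projection onto it. This is the conditional expectation for a partition of the countable set $\Omega$, so it preserves non-negativity and strict positivity. We write $P_s$ for $P_{\{s\}}$.

If $R$ is a finite residue, then $\Gamma_R\backslash R$ embeds in $\Omega$. By the orbit–stabiliser theorem, the restriction of $\mu$ to it is proportional to the image of counting measure on $R$. Hence, for spherical $J$, the space $\mathcal H$ is an orthogonal sum of rescaled copies of $\ell^2(R)^{\Gamma_R}$, one for each orbit of $J$-residues. In particular $P_J$ averages over $J$-residues.

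On a rank two residue, the norm of $P_sP_t-P_{\{s,t\}}$ is the second singular value of the incidence matrix divided by $\sqrt{(a+1)(b+1)}$. Therefore
$$\|P_sP_t-P_{\{s,t\}}\|\le\lambda:=2/\sqrt q\qquad(s\ne t).\tag{3.1}$$

The next lemma is a standard local-to-global estimate; compare [DJ]. We use the squaring argument of [FNW].

**Lemma 3.1.** *Suppose $q\ge16r^2$, and let $J\subseteq S$.*

*(a) For $f\in\mathcal H$, we have $\|f-P_Jf\|^2\le2\sum_{s\in J}\|f-P_sf\|^2$.*

*(b) For $f\in\mathcal H_J$ and $s\notin J$, we have $\|P_sf-P_{J\cup\{s\}}f\|\le\sqrt{2r}\,\lambda\|f\|$.*

*Proof.* Put $N_s=1-P_s$. Any two orthogonal projections satisfy $\|P+P'\|\le1+\|PP'\|$. By (3.1), the operator $N_s+N_t$ is therefore at least $1-\lambda$ on $\mathcal H_{\{s,t\}}^\perp$. It vanishes on $\mathcal H_{\{s,t\}}$. Hence $(N_s+N_t)^2\ge(1-\lambda)(N_s+N_t)$, that is,
$$N_sN_t+N_tN_s\ge-\lambda(N_s+N_t).$$
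For $D=\sum_{s\in J}N_s$ this gives $D^2\ge(1-r\lambda)D\ge D/2$. Since $D\ge0$ and $\ker D=\mathcal H_J$, we get $D\ge\frac12(1-P_J)$. This is (a).

For (b), note that $N_sP_sf=0$. For $t\in J$ we have
$$N_tP_sf=N_t(P_sP_t-P_{\{s,t\}})f,$$
which has norm at most $\lambda\|f\|$. Now apply (a) to $P_sf$ and $J\cup\{s\}$. ∎

**Lemma 3.2.** *Let $\Delta$ be a finite $16r^2$-thick building of rank at most $r$. If $A\subseteq\Delta$ is non-empty and $\varepsilon$-full, then $|\Delta\setminus A|\le2r\varepsilon|\Delta|$.*

*Proof.* Take $\Gamma=1$ and $f=1_A$. Then $\|f-P_sf\|^2=\int_A(1-P_sf)\,d\mu\le\varepsilon\mu(A)$, while $\|f-P_Sf\|^2=\mu(A)(1-\mu(A))$. Apply Lemma 3.1(a). ∎

## 4. The Morse function

A *ranking* of a building $\mathcal C$ is a function $u$ from the set of all residues to $(0,\infty]$ such that residues of different types have different values. Single chambers, non-spherical residues and $\mathcal C$ itself all count as residues.

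The residues containing a given residue $Q$ have distinct types. Let $\widehat Q$ be the one on which $u$ is largest, and put $h(Q)=u(\widehat Q)$. For $Q\subseteq Q'$, the definitions give
$$h(Q')\le h(Q),\qquad\text{with equality if and only if }Q'\subseteq\widehat Q.\tag{4.1}$$

For $0<\varepsilon<1$, call the ranking *$\varepsilon$-tame* if every panel $p$ contains at least $(1-\varepsilon)|p|$ chambers $c$ with $h(c)=h(p)$.

**Proposition 4.1.** *Given $r\ge1$ and $0<\varepsilon<1$, there are constants $q'(r,\varepsilon)$ and $C(r,\varepsilon)\ge1$ with the following property. In the setting of §3, let $q\ge q'(r,\varepsilon)$ and let $v\in\mathcal H$ be strictly positive. Then there is a finite-valued, $\Gamma$-invariant, $\varepsilon$-tame ranking $u$ such that*
$$u(c)\ge v(c)\ \text{ for all chambers }c,\qquad u(\mathcal C)\le C(r,\varepsilon)\|v\|.$$

*Proof.* Put $\eta=2^{-r-1}\varepsilon$ and $\theta=\eta/(3r)$. Choose $q'(r,\varepsilon)$ so large that $\lambda\le\theta^r/(2r)$. Then Lemma 3.1 applies.

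Let $\mathcal K$ be the set of tuples $g=(g_J)_{J\subseteq S}$ with $0\le g_J\in\mathcal H_J$. It is complete for the norm $\|g\|_\theta=\sum_J\theta^{|J|}\|g_J\|$. Define $\Phi:\mathcal K\to\mathcal K$ by
$$
\begin{aligned}
(\Phi g)_\emptyset&=v,\\
(\Phi g)_{\{s\}}&=\eta^{-1}P_sg_\emptyset+\eta^{-1}\sum_{I\not\ni s}\bigl|P_sg_I-P_{I\cup\{s\}}g_I\bigr|,\\
(\Phi g)_J&=\eta^{-1}\sum_{s\in J}P_J\,g_{J\setminus\{s\}}\qquad(|J|\ge2).
\end{aligned}
$$
The functions inside the absolute values are constant on $s$-panels, so $\Phi$ is well defined.

The terms without absolute values contribute at most $r\theta/\eta=1/3$ to the Lipschitz constant of $\Phi$. By Lemma 3.1(b), the remaining terms contribute at most
$$(r\theta/\eta)\sqrt{2r}\,\lambda\,\theta^{-r}\le1/3.$$
So $\Phi$ is a contraction. Its fixed point $g$ satisfies $\|g\|_\theta\le3\|\Phi0\|_\theta=3\|v\|$. By induction on $|J|$, every $g_J$ is strictly positive. For $s\notin I$, the fixed point equation gives the pointwise inequality
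$$P_sg_I\le P_{I\cup\{s\}}g_I+\bigl|P_sg_I-P_{I\cup\{s\}}g_I\bigr|\le\eta\,\bigl(g_{I\cup\{s\}}+g_{\{s\}}\bigr).\tag{4.2}$$

Each $g_J$ takes only countably many values. We can therefore choose $\alpha_J\in[1,2]$ so that the functions $\alpha_Jg_J$ have pairwise disjoint ranges. For a residue $R$ of type $J$, let $u(R)$ be the value of $\alpha_Jg_J$ on $R$. This is an invariant ranking with $u(c)\ge v(c)$. Since $g_S$ is constant, $u(\mathcal C)\le6\theta^{-r}\|v\|$.

It remains to check tameness. Let $p$ be an $s$-panel. If $c\in p$ and $h(c)\ne h(p)$, then by (4.1) the residue $\widehat c$ has some type $I\not\ni s$, and $g_I(c)\ge h(p)/2$. By (4.2), the average of $g_I$ over $p$ is at most $2\eta h(p)$. By Markov's inequality, at most $4\eta|p|$ chambers of $p$ satisfy $g_I(c)\ge h(p)/2$. There are at most $2^{r-1}$ choices of $I$, and $2^{r-1}\cdot4\eta=\varepsilon$. ∎

For the rest of this section, let $u$ be any $\varepsilon$-tame ranking of a building with finite panels. For a spherical residue $Q$ put
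$$Q^0=\{c\in Q:h(c)=h(Q)\}.$$

**Lemma 4.2.** *The set $Q^0$ is non-empty and $\varepsilon$-full in the building $Q$. A residue $Q'\subseteq Q$ meets $Q^0$ if and only if $h(Q')=h(Q)$.*

*Proof.* Let $c$ minimise $h$ among the chambers of $Q$, and let $p\subseteq Q$ be a panel containing $c$. By tameness, some chamber of $p$ has value $h(p)$. Hence $h(c)=h(p)$, and so $p\subseteq\widehat c$. The type of $\widehat c$ thus contains the type of $Q$. It follows that $Q\subseteq\widehat c$, so $c\in Q^0$.

If $Q'$ contains $c\in Q^0$, then $h(Q)\le h(Q')\le h(c)=h(Q)$. Conversely, if $h(Q')=h(Q)$, then $\emptyset\ne(Q')^0\subseteq Q^0$. In particular, a panel $p\subseteq Q$ that meets $Q^0$ satisfies $p^0\subseteq Q^0$. Fullness now follows from tameness. ∎

Let $\mathcal L$ be a family of spherical subsets of $S$ that is closed under taking subsets. Consider the order complex of the poset of residues with type in $\mathcal L$. On its vertices define
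$$f(Q)=(h(Q),\operatorname{rank}Q),$$
ordered lexicographically. Adjacent vertices have different ranks, and hence different values.

For $I\in\mathcal L$ and $E\subseteq S\setminus I$, let $\mathcal L(I,E)$ be the simplicial complex of non-empty sets $F\subseteq E$ with $I\cup F\in\mathcal L$.

**Lemma 4.3.** *Let $Q$ have type $I\in\mathcal L$, and let $E$ be the cotype of $\widehat Q$. The descending link of $Q$ is the join of a lower part, equal to $Q(Q^0)$, and an upper part, homotopy equivalent to $\mathcal L(I,E)$.*

*Proof.* A residue $Q'\subsetneq Q$ is descending exactly when $h(Q')=h(Q)$. By Lemma 4.2, this means that it meets $Q^0$.

A residue $Q'\supsetneq Q$ is descending exactly when $h(Q')<h(Q)$. By (4.1), this means that its type $I'$ meets $E$. So the upper part is the poset $\{I'\in\mathcal L:I'\supseteq I,\ I'\cap E\ne\emptyset\}$. The order-preserving map $I'\mapsto I\cup(I'\cap E)\subseteq I'$ is a deformation retraction onto a copy of the face poset of $\mathcal L(I,E)$. ∎

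## 5. Proof of Theorem E

We use induction on $d$. The cases $d\le1$ are trivial, so let $d\ge2$.

By the Feit–Higman theorem, the orders of the Weyl groups of finite thick buildings of rank $d$ are bounded by some number $N$. Put
$$\varepsilon'=\min\{\varepsilon_{d-1}/2,\ 1/(5d)\},\qquad C=C(d,\varepsilon').$$
Choose $\varepsilon=\varepsilon_d\in(0,\varepsilon']$ with $C\sqrt{2d(N+1)\varepsilon}<1$. Put
$$q_d=\max\{q_{d-1},\ q'(d,\varepsilon'),\ 16d^2,\ 1/\varepsilon\}.$$

Let $\Delta$ and $A$ be as in the theorem. By induction we may assume that $\Delta$ has rank $d$. Let $\mu$ be the uniform probability measure on $\Delta$.

**Step 1: a large subset $Z\subseteq A$ with $\Delta(Z)$ highly connected.**

Choose a pair $(c,x)$ of opposite chambers uniformly at random. Let $w_0$ be the longest element of $W$. The apartment through $c$ and $x$ consists of the chambers $y_w$, for $w\in W$, determined by
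$$\delta(c,y_w)=w,\qquad\delta(y_w,x)=w^{-1}w_0.$$
Panels of the same type have the same size, since this holds in each rank two residue. So the number of chambers at a given Weyl distance from a chamber $y$ does not depend on $y$. The number of opposite pairs with $y_w=y$ is a product of two such numbers. Hence each $y_w$ is uniformly distributed.

By Lemma 3.2, the apartment fails to lie in $A$ with probability at most $2dN\varepsilon$. Fix a chamber $c$ for which the conditional probability is at most $2dN\varepsilon$. Let $Z$ be the union of all apartments that contain $c$ and lie in $A$. The chambers opposite $c$ form an $\varepsilon$-full set, so its complement has measure at most $2d\varepsilon$. Therefore
$$\mu(\Delta\setminus Z)\le2d(N+1)\varepsilon<1.$$

Apartments are convex, so $Z$ contains every minimal gallery from $c$ to a chamber of $Z$. In particular, if a residue meets $Z$, then the projection of $c$ to that residue lies in $Z$.

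Order $Z$ by increasing distance from $c$, and let $x\in Z\setminus\{c\}$. The $I$-residue of $x$ contains an earlier chamber of $Z$ exactly when $x$ is not the projection of $c$ to it. This happens exactly when $I$ contains a right descent of $\delta(c,x)$. So the simplex $x$ meets the earlier simplices in a non-empty union of codimension one faces. The order is a shelling, and $\Delta(Z)$ is $(d-2)$-connected.

**Step 2: a ranking whose lowest level lies in $Z$.**

Let $v=1_{\Delta\setminus Z}+\kappa$, with $\kappa>0$ so small that $C\|v\|<1$. Proposition 4.1 gives an $\varepsilon'$-tame ranking with $u(\Delta)<1<u(x)$ for all chambers $x\notin Z$. Thus
$$\Delta^0\subseteq Z\subseteq A.$$

**Step 3: Morse theory on $\Delta(A)$.**

Let $\mathcal L$ be the family of proper subsets of $S$, and restrict $f$ to $\Delta(A)$. By Lemma 4.2, the sublevel complex $\{h=u(\Delta)\}$ is $\Delta(\Delta^0)$. Let $Q$ be a vertex of $\Delta(A)$ outside it, of type $I$. The cotype $E$ of $\widehat Q$ is then non-empty.

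Every residue containing $Q$ meets $A$. So the upper part of the descending link is still homotopy equivalent to $\mathcal L(I,E)$. This complex is a simplex if $I\cup E\ne S$, and a sphere of dimension $d-|I|-2$ otherwise. In both cases it is $(d-|I|-3)$-connected.

The lower part consists of the residues $Q'\subsetneq Q$ that meet both $A$ and $Q^0$. If any residue $Q'\subseteq Q$ meets both sets, then both intersections are non-empty and $\varepsilon'$-full in $Q'$. By Lemma 3.2, each contains at least $3/5$ of $Q'$, so $Q'$ meets $A\cap Q^0$.

It follows that $A\cap Q^0$ is non-empty and that the lower part is $Q(A\cap Q^0)$. The set $A\cap Q^0$ is $2\varepsilon'$-full in $Q$. By induction, the lower part is $(|I|-2)$-connected.

The descending link is therefore $(d-3)$-connected. By the Morse lemma, the map
$$\pi_j(\Delta(\Delta^0))\to\pi_j(\Delta(A))$$
is onto for $0\le j\le d-2$. It factors through $\pi_j(\Delta(Z))$, which is trivial by Step 1. Hence $\Delta(A)$ is $(d-2)$-connected. ∎

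## 6. Proof of Theorem A

From now on $\mathcal L$ is the family of all spherical subsets. The order complex of §4 is then the Davis complex $X$.

### 6.1. Descending links

**Lemma 6.1.** *Let $u$ be an $\varepsilon_r$-tame ranking of a $q_r$-thick building of rank at most $r$. Let $\mathcal E$ be a family of subsets of $S$ closed under supersets, and let $k\ge0$. Let $Q$ be a spherical residue such that the cotype of $\widehat Q$ lies in $\mathcal E$.*

*If $L_E$ is $(k-1)$-acyclic over $\Lambda$ for all $E\in\mathcal E$, then so is the descending link of $Q$. The same holds with "$(k-1)$-connected" in place of "$(k-1)$-acyclic".*

*Proof.* We first claim that $\mathcal L(I,E)$ is $(k-1-|I|)$-acyclic whenever $E\in\mathcal E$ and $I$ is spherical and disjoint from $E$. For $I=\emptyset$ this is the hypothesis.

Otherwise choose $t\in I$ and put $I'=I\setminus\{t\}$. The complex $\mathcal L(I',E\cup\{t\})$ is obtained from $\mathcal L(I',E)$ by attaching a cone with apex $t$ over $\mathcal L(I,E)$. This gives an exact sequence
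$$\widetilde H_{j+1}(\mathcal L(I',E\cup\{t\}))\to\widetilde H_j(\mathcal L(I,E))\to\widetilde H_j(\mathcal L(I',E)).$$
By induction on $|I|$, both outer terms vanish for $j\le k-1-|I|$. This proves the claim.

Now let $I$ be the type of $Q$ and $E$ the cotype of $\widehat Q$. If $I=\emptyset$, the descending link is homotopy equivalent to $L_E$, and we are done.

Otherwise, by Lemma 4.2 and Theorem E, the complex $Q(Q^0)$ is $(|I|-2)$-connected of dimension $|I|-1$. So it is contractible or homotopy equivalent to a wedge of $(|I|-1)$-spheres. By Lemma 4.3, the $j$-th reduced homology of the descending link is a direct sum of copies of $\widetilde H_{j-|I|}(\mathcal L(I,E))$. By the claim, it vanishes for $j\le k-1$.

For the homotopical statement, take $\Lambda=\mathbb Z$. By the Hurewicz theorem it remains to check simple connectivity when $k\ge2$.

* If $|I|=1$, the lower part is non-empty and the upper part is connected.
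* If $|I|=2$, the lower part is connected and the upper part is non-empty.
* If $|I|\ge3$, the lower part is simply connected.

In each case the join is simply connected. ∎

### 6.2. The complement of a residue

For a residue $R$, let $Y_R$ be the full subcomplex of $X$ on the spherical residues that are not contained in $R$. The next lemma holds in every building.

**Lemma 6.2.** *Let $R$ have cotype $E$, and let $c\in R$. Send each simplex $F$ of $L_E$ to the $F$-residue of $c$. This embeds the barycentric subdivision of $L_E$ as a retract of $Y_R$.*

*Proof.* Put $J=S\setminus E$. Write $x\preceq y$ if $\ell(y)=\ell(x)+\ell(x^{-1}y)$, that is, if $x$ is a prefix of $y$. Let $\bar x$ be the shortest element of $W_Jx$.

The map $x\mapsto\bar x$ preserves $\preceq$. To see this, suppose $\ell(xs)>\ell(x)$. By Deodhar's lemma, either $\bar xs\in W_J\bar x$, or $\bar xs$ is the shortest element of its coset. In the first case $\overline{xs}=\bar x$. In the second case, write $x=a\bar x$ with $a\in W_J$. Then
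$$\ell(a)+\ell(\bar xs)=\ell(xs)=\ell(a)+\ell(\bar x)+1,$$
so $\bar x\preceq\bar xs=\overline{xs}$.

For a spherical residue $Q$ of type $I$, the set $\delta(c,Q)$ is a coset $wW_I$. Let $w_Q$ be its longest element. Every element of the coset is a prefix of $w_Q$. Hence $Q\subseteq Q'$ implies $w_Q\preceq w_{Q'}$. Also, $Q\subseteq R$ if and only if $w_Q\in W_J$. Define
$$\rho(Q)=\{s\in S:\ell(s\,\overline{w_Q})<\ell(\overline{w_Q})\}.$$

Descent sets are spherical. The set $\rho(Q)$ is contained in $E$, and it is non-empty when $Q\not\subseteq R$. Left descent sets increase along $\preceq$, so $\rho$ is order-preserving. Thus $\rho$ maps $Y_R$ to the barycentric subdivision of $L_E$.

If $Q$ is the $F$-residue of $c$, with $F\subseteq E$ spherical, then $w_Q=\overline{w_Q}$ is the longest element of $W_F$. So $\rho(Q)=F$. ∎

### 6.3. The filtration

Put $\varepsilon=\varepsilon_r/2$ and
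$$q(r)=\max\{q_r,\ q'(r,\varepsilon),\ 1/\varepsilon\}.$$
Let $\Gamma$ be as in Theorem A, and write $\mathcal E=\mathcal E(\Gamma)$.

Choose an increasing exhaustion of $\Omega$ by finite sets $\Omega_i$ with $\mu(\Omega\setminus\Omega_i)\le4^{-i}$. The function
$$v=1+\sum_{i\ge1}1_{\Omega\setminus\Omega_i}$$
lies in $\mathcal H$ and has finite sublevel sets in $\Omega$. Let $u$ be the $\varepsilon$-tame ranking given by Proposition 4.1. Let $X_t$ be the full subcomplex of $X$ on the vertices $Q$ with $h(Q)\le t$.

By Lemma 4.2, every vertex of $X_t$ contains a chamber $c$ with $v(c)\le h(c)\le t$. So the $X_t$ form an exhaustion of $X$ by invariant cocompact subcomplexes. In particular, $f$ takes finitely many values on each $X_t$, and its image is well-ordered. Stabilisers in $\Gamma$ of vertices of $X$ are finite.

There are only finitely many orbits of residues whose cotype is not in $\mathcal E$. Choose $t_0$ larger than all values of $u$ on these residues, and large enough that $X_{t_0}\ne\emptyset$. Then
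$$h(Q)>t_0\ \Longrightarrow\ \text{the cotype of }\widehat Q\text{ lies in }\mathcal E.\tag{6.1}$$

### 6.4. Sufficiency

Suppose that $L_E$ is $(k-1)$-acyclic over $\Lambda$ for all $E\in\mathcal E$. By (6.1), Lemma 6.1 and the Morse lemma, $H_j(X,X_t;\Lambda)=0$ for $j\le k$ and $t\ge t_0$. Since $X$ is contractible, these $X_t$ are $(k-1)$-acyclic. By Brown's criterion, $\Gamma$ is of type $FP_k(\Lambda)$.

If the $L_E$ are $(k-1)$-connected, the same argument shows that $X_{t_0}$ is $(k-1)$-connected. So $\Gamma$ is of type $F_k$.

### 6.5. Necessity

Let $E\in\mathcal E$ and $t\ge t_0$. There are finitely many orbits of chambers with $h\le t$, and infinitely many orbits of residues of cotype $E$. So some residue $R$ of cotype $E$ contains no chamber with $h\le t$. By Lemma 4.2,
$$X_{t_0}\subseteq X_t\subseteq Y_R.\tag{6.2}$$

Define a new ranking $u_*$ by setting $u_*(R)=\infty$ and keeping all other values of $u$. It need not be invariant. For $Q\subseteq R$ we have $h_*(Q)=\infty$. For $Q\not\subseteq R$, neither $\widehat Q$ nor $h(Q)$ changes.

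On a panel contained in $R$, the function $h_*$ is identically $\infty$. Any other panel meets $R$ in at most one chamber. Since panels have more than $1/\varepsilon$ chambers, $u_*$ is $2\varepsilon$-tame, that is, $\varepsilon_r$-tame.

Both $X_{t_0}$ and $Y_R$ are sublevel complexes of the Morse function of $u_*$. By (6.1), Lemma 6.1 applies to $u_*$ at every vertex of $Y_R$ outside $X_{t_0}$.

**Homology.** Let $\Gamma$ be of type $FP_k(\Lambda)$. Suppose that $\widetilde H_j(L_E;\Lambda)\ne0$ for some $E\in\mathcal E$ and some $j<k$. Choose such a pair with $j$ minimal. Then $j\ge0$, because $\emptyset\notin\mathcal E$.

By Brown's criterion there is $t\geq t_0$ such that $\widetilde H_j(X_{t_0};\Lambda)\to\widetilde H_j(X_t;\Lambda)$ is zero. Choose $R$ as above for this $E$ and $t$.

By minimality of $j$, all $L_{E'}$ with $E'\in\mathcal E$ are $(j-1)$-acyclic. Lemma 6.1 and the Morse lemma then show that
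$$\widetilde H_j(X_{t_0};\Lambda)\to\widetilde H_j(Y_R;\Lambda)$$
is onto. By (6.2) this map is zero, so $\widetilde H_j(Y_R;\Lambda)=0$. This contradicts Lemma 6.2, and proves part 1.

**Homotopy.** Let $\Gamma$ be of type $F_k$. By part 1, every $L_E$ with $E\in\mathcal E$ is $(k-1)$-acyclic over $\mathbb Z$, and in particular connected. It remains to show that each is simply connected when $k\ge2$.

In that case $\Gamma$ is finitely presented, and $X_{t_0}$ is connected by §6.4. Choose $t$ so that $\pi_1(X_{t_0})\to\pi_1(X_t)$ is trivial. Given $E\in\mathcal E$, choose $R$ as above. By Lemma 6.1 and the Morse lemma, the pair $(Y_R,X_{t_0})$ is 1-connected. By (6.2), $Y_R$ is therefore simply connected, and so is its retract $L_E$. This proves part 2. ∎

**Remark.** The 2-sphericity of the building was used only to obtain (3.1). Theorem A therefore also holds for a lattice on a $q(r)$-thick building of any type of rank at most $r$, provided that $\|P_sP_t-P_{\{s,t\}}\|\le2/\sqrt{q(r)}$ whenever $st$ has infinite order.

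## 7. Proofs of Corollary B and Theorem C

Suppose $W$ is $n$-spherical and $E\ne\emptyset$. Then $L_E$ contains the $(n-1)$-skeleton of the simplex on $E$, so
$$L_E\text{ is }(n-2)\text{-connected}.\tag{7.1}$$

*Proof of Corollary B.* Part 1 follows from (7.1) and Theorem A.

For part 2, let $S_i$ be the type set of $\mathcal C_i$. It is non-spherical, and all its proper subsets are spherical. So $L$ is the join of the boundaries of the simplices on the sets $S_i$.

If some $E\cap S_i$ is a non-empty proper subset of $S_i$, then $L_E$ is a cone. Otherwise $E=\bigcup_{i\in I}S_i$ for some $I$, and $L_E$ is a sphere of dimension $\sum_{i\in I}d_i-1$. In that case the residues of cotype $E$ correspond equivariantly to the chambers of $\prod_{i\in I}\mathcal C_i$. Theorem A gives the result. ∎

Now let $G$ be a twin building group with $q$-thick buildings. The product $\mathcal C=\mathcal C_+\times\mathcal C_-$ is a building with type set $S_+\sqcup S_-$ and nerve $L*L$. We use the following standard facts; see [AB, §§5.8, 6.3] and [AG, §3].

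* **(T1)** For fixed $y\in\mathcal C_-$, the function $\delta^*(\cdot,y)$ takes two values $w,sw$ on each $s$-panel of $\mathcal C_+$. It takes the longer value exactly once. The same holds for panels of $\mathcal C_-$, with values $w,ws$.
* **(T2)** The $G$-orbits on $\mathcal C$ are the fibres of $\delta^*:\mathcal C\to W$. The stabiliser of a pair at codistance $w$ is finite, of order at least $q^{\ell(w)}$.

Let $T\subseteq S$ and $J=S\setminus T$. An element $w\in W_T$ has no left or right descent in $J$, so it is the unique shortest element of $W_JwW_J$. Combined with (T1), this gives:

* **(T3)** Suppose a residue $R\subseteq\mathcal C$ of cotype $T_+\sqcup T_-$ contains a pair at codistance $w\in W_T$. Then $w$ is the unique shortest element of $\delta^*(R)$.

*Proof of Theorem C.* By (T2), the covolume sum for $G$ on $\mathcal C$ is at most
$$\sum_{w\in W}q^{-\ell(w)}\le\sum_{m\ge0}(|S|/q)^m<\infty.$$
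The sum for $B$ on $\mathcal C_+$ is the same. So both groups are lattices, as was shown by Rémy [Ré] and Carbone–Garland.

Choose a non-spherical set $T$ of size $n+1$. Then $L_T$ is an $(n-1)$-sphere. Since $W_T$ is infinite, (T3) shows that $T_+\sqcup T_-\in\mathcal E(G)$. The full subcomplex on this set is $L_T*L_T$, a $(2n-1)$-sphere. By Theorem A, $G$ is not of type $FP_{2n}(\Lambda)$.

The group $G$ is transitive on $\mathcal C_+$ and on $\mathcal C_-$. It is therefore transitive on the residues of any cotype contained in $S_+$ or in $S_-$. So every member of $\mathcal E(G)$ has the form $E_+\sqcup E_-$ with both parts non-empty. By (7.1), the join $L_{E_+}*L_{E_-}$ is $(2n-2)$-connected. Hence $G$ is of type $F_{2n-1}$.

The group $B$ is of type $F_{n-1}$ by Corollary B. Let $c_-$ be the chamber that it stabilises. By (T1), each residue of cotype $T$ in $\mathcal C_+$ determines a coset $W_{S\setminus T}\,w$ of codistances to $c_-$, and this coset is $B$-invariant. The elements of $W_T$ give infinitely many such cosets. So $T\in\mathcal E(B)$, and $B$ is not of type $FP_n(\Lambda)$. ∎

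## 8. Proof of Theorem D

This proof uses only Brown's criterion, Lemma 6.2 and (T1)–(T3). None of these requires large thickness or 2-sphericity.

Let $X$ be the Davis complex of $\mathcal C=\mathcal C_+\times\mathcal C_-$. For a chamber $x\in\mathcal C$ put $|x|=\ell(\delta^*(x))$. Let $X_m$ be the full subcomplex on the spherical residues that contain a chamber with $|x|\le m$. By (T2), $G$ acts on $X$ with finite stabilisers and is cocompact on each $X_m$. By Brown's criterion, it suffices to show that
$$H_1(X_0;\Lambda)\to H_1(X_m;\Lambda)\quad\text{is non-zero for every }m\ge0.$$

Choose $T=\{s,t\}$ with $W_T$ infinite dihedral. Let $\mathcal D_\pm$ be the $T$-residues of two opposite chambers, and put $\mathcal D=\mathcal D_+\times\mathcal D_-$. By (T1), $\delta^*(\mathcal D)=W_T$.

Each $\mathcal D_\pm$ is the edge set of a tree. Let $\Pi$ be the product of these two trees. Its squares are the chambers of $\mathcal D$, and its barycentric subdivision is the Davis complex of $\mathcal D$, a subcomplex of $X$. Let $\Pi_m\subseteq X_m$ be the union of the closed squares $x$ with $|x|\le m$.

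**Step 1: $H_1(\Pi_0;\Lambda)\to H_1(\Pi_m;\Lambda)$ is onto.**

Let $x=(x_+,x_-)\in\mathcal D$ have codistance $w$ of length $m\ge1$. There are unique $a,b\in T$ with $\ell(aw)=\ell(wb)=m+1$. Since $W_T$ is infinite dihedral, $\ell(awb)=m+2$.

Let $p_+$ be the $a$-panel of $x_+$ and $p_-$ the $b$-panel of $x_-$. By (T1), some $(y_+,y_-)\in p_+\times p_-$ has codistance $awb$. For $z_\pm\in p_\pm\setminus\{y_\pm\}$, (T1) then gives
$$\delta^*(z_+,y_-)=wb,\qquad\delta^*(y_+,z_-)=aw,\qquad\delta^*(z_+,z_-)=w.$$
So the squares of $\Pi_m$ at the vertex $p_+\times p_-$ form the *block*
$$(p_+\setminus\{y_+\})\times(p_-\setminus\{y_-\}).$$
Both factors have at least two elements. All squares in the block have codistance $w$, so the blocks partition the squares with $|x|=m$.

The union of the closed squares of a block is a cone with apex $p_+\times p_-$. Its base consists of the sides that do not contain the apex. It is a subdivided complete bipartite graph, and so is connected.

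Each side in the base is a panel whose type shortens $w$. By (T1), the base therefore lies in $\Pi_{m-1}$. Every other cell of the cone contains the apex, so it lies in no square of $\Pi_m$ outside the block.

Thus $\Pi_m$ is obtained from $\Pi_{m-1}$ by coning off connected graphs. It follows that $H_1(\Pi_{m-1};\Lambda)\to H_1(\Pi_m;\Lambda)$ is onto, and Step 1 follows by induction.

**Step 2: a cycle of $\Pi_m$ that does not bound in $X_m$.**

Given $m\ge0$, choose $x\in\mathcal D$ with $|x|=m+1$. Let $R$ be the residue of cotype $E=T_+\sqcup T_-$ through $x$. By (T3), every chamber $y\in R$ has $|y|\ge m+1$. So $X_m\subseteq Y_R$.

The types of $R$ and $\mathcal D$ are disjoint, so $R\cap\mathcal D=\{x\}$. Hence every closed square of $\Pi$ other than $x$ lies in $Y_R$.

In the block of $x$, choose a $2\times2$ sub-block containing $x$. Its four squares form a disc, whose boundary $\gamma$ lies in $\Pi_m$. The three squares other than $x$ show that $\gamma$ is homologous in $Y_R$ to the boundary $\partial x$ of the square $x$.

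The complex $L_E$ is a 4-cycle, and $\partial x$ is its embedded copy from Lemma 6.2, with $c=x$. Since this circle is a retract of $Y_R$, the class of $\gamma$ is non-zero in $H_1(Y_R;\Lambda)$. It is therefore non-zero in $H_1(X_m;\Lambda)$.

By Step 1, this class comes from $\Pi_0\subseteq X_0$. So $H_1(X_0;\Lambda)\to H_1(X_m;\Lambda)$ is non-zero, as required. ∎
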